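\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\begin{center}
{\bf\Large Finite time collapse of the Ricci flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent
{\bf Abstract} \ We study Ricci flows on closed manifolds which lose all their volume in finite time, and in particular those which become extinct. We show that every such flow has a Type I blow-up limit which is the product of a Euclidean space and a \emph{compact}, possibly singular, shrinking soliton of dimension at least two. The smallest dimension of such a soliton controls the rate of decay of the volume. No assumption is made on the dimension or the curvature. This is a Riemannian counterpart of the theorem that a K\"ahler-Ricci flow can collapse in finite time only along a Fano fibration.

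\section{Introduction}

A basic problem about the Ricci flow is to describe how a manifold can disappear under it. Let $M$ be a closed connected manifold of dimension $n\geq 3$, and consider a smooth solution of
\begin{equation}\label{flow}
\frac{\partial g}{\partial t}=-2\Ric(g), \qquad t\in[0,T), \quad T<\infty .
\end{equation}
Write $V(t)=\Vol(M,g(t))$. We say that the flow \emph{collapses} if $V(t)\to0$ as $t\to T$, and that it \emph{becomes extinct} if its diameter tends to $0$. Extinction implies collapse, by Proposition \ref{basic}(5) below.

If $g$ is K\"ahler, both phenomena are understood. For an integral initial class, Song \cite{S} used the base-point-free theorem to show that the limiting class is that of a semi-ample divisor $L$. He proved that the flow becomes extinct exactly when the Iitaka dimension of $L$ is zero, in which case $M$ is Fano. Tosatti and Zhang \cite{TZ} treated arbitrary K\"ahler classes on threefolds, and the transcendental base-point-free theorem of Hacon and Xie \cite{HX} has settled their conjectures in all dimensions. Thus a collapsing K\"ahler-Ricci flow always determines a fibration with Fano general fibre. Jian and Song \cite{JS1}, \cite{JS2} have proved Type I bounds for the scalar curvature and for the diameters of the fibres.

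If $g$ is only Riemannian, there is no cohomology class to produce a fibration. For $n=3$ one has Perelman's canonical neighborhoods \cite{P}. In higher dimensions, Bamler \cite{B1}, \cite{B2}, \cite{B3} proved that singularities are modeled on shrinking solitons with singular sets of codimension at least four, and Fang and Li \cite{FL} developed a structure theory for the limit space at the singular time. The solitons obtained in this way are in general noncompact, and no bound is known for their scalar curvature. The Riemannian substitute for a Fano fibre should be a compact shrinking soliton. Our main result is that such a fibre is always present.

\begin{theorem}\label{main1}
Suppose that the Ricci flow (\ref{flow}) collapses. Then there are times $s_i\to T$ and a compact gradient shrinking soliton $N$ of dimension $m\geq2$, smooth outside a closed set of codimension at least four, such that
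$$\big(M,\ (T-s_i)^{-1}g(s_i)\big)\longrightarrow N\times\RR^{n-m}$$
in the sense of Theorem \ref{limit}. Moreover, given $0<a_i<b_i\to0$ with $a_i/b_i\to0$, one can arrange along a subsequence that $a_i\leq\sqrt{T-s_i}\leq b_i$.
\end{theorem}

The dimension of the fibre is tied to the decay of the volume. We call a shrinking soliton a \emph{model} of the flow if it is a blow-up limit whose vertex lies at the time $T$ (Definition \ref{admissible} and Theorem \ref{limit}). Let
$$\kappa=\max\{k~|~\text{some model splits off }\RR^k\}.$$
This integer plays the role of the real dimension of the base of the Iitaka fibration in \cite{S}.

\begin{theorem}\label{main2}
If $N\times\RR^\kappa$ is a model of the Ricci flow (\ref{flow}), then $N$ is compact. Furthermore, exactly one of the following holds.
\begin{enumerate}
\item $\kappa=n$, and $V(t)$ is bounded below by a positive constant.
\item $0<\kappa\leq n-2$, the ratio $V(t)/(T-t)^{n/2}$ is unbounded, and for every $\epsilon>0$,
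$$V(t)\leq C_\epsilon\,(T-t)^{\frac{n-\kappa}{2}-\epsilon}.$$
\item $\kappa=0$, every model is compact, and $C^{-1}(T-t)^{n/2}\leq V(t)\leq C(T-t)^{n/2}$.
\end{enumerate}
\end{theorem}

Compact shrinking solitons of dimension two and three are round. So the volume alone can force a cylindrical singularity.

\begin{corollary}\label{main3}
Suppose that the Ricci flow (\ref{flow}) collapses.
\begin{enumerate}
\item If $\limsup_{t\to T}(T-t)^{-\gamma}V(t)>0$ for some $\gamma<2$, then a round cylinder $(S^m/\Gamma)\times\RR^{n-m}$ with $2\leq m\leq2\gamma$ is a smooth blow-up limit of the flow.
\item If $n=4$, then either a round cylinder $S^2\times\RR^2$, $\mathbf{RP}^2\times\RR^2$ or $(S^3/\Gamma)\times\RR$ is a smooth blow-up limit, or $V(t)$ is comparable to $(T-t)^2$ and every model is a compact orbifold soliton.
\end{enumerate}
\end{corollary}

The proof is a dimension reduction: if $N\times\RR^k$ is a model and $N$ is not compact, we find a model which splits off $\RR^{k+1}$. Splitting at infinity was proved by Naber \cite{N} for smooth shrinking solitons of bounded curvature, and it has been studied under scalar curvature bounds by Munteanu and Wang \cite{MW} and by Bertellotti and Buzano \cite{BB}. Here $N$ may be singular and have unbounded scalar curvature, so we argue differently. We show that noncompactness makes the Gaussian concentration inequality of Hein and Naber \cite{HN} asymptotically sharp in a direction transverse to $\RR^k$. We then read Herbst's exponential moment argument (see \cite{L}) backwards, on the smooth flow. This yields a point at which $k+1$ solutions of the heat equation have lost almost none of their gradient, and the flow splits there. The upper bound in case 2 of Theorem \ref{main2} comes from Bamler's quantitative stratification; what is new is that its exponent is half the dimension of a compact fibre.

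\begin{remark}
The product of a round $S^m$ and a flat torus shows that the exponent $(n-\kappa)/2$ cannot be raised. Singularities of $N$ cannot be excluded, even for the K\"ahler-Ricci flow on Fano manifolds \cite{LTZ}. The results fall short of the full K\"ahler picture in three respects. We obtain the fibre as a blow-up limit and do not construct a fibration of $M$. We do not remove the $\epsilon$ in case 2. In case 3 we do not prove the diameter bound $C\sqrt{T-t}$, which is Perelman's theorem in the K\"ahler setting.
\end{remark}

\section{Shrinking limits at the singular time}

Let $\Box=\partial_t-\Delta$, let $K(x,t;y,s)$ be its heat kernel, and set $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_{g(s)}$. These are probability measures, and for a smooth function $\phi$ on space-time,
\begin{equation}\label{dual}
\frac{d}{ds}\int\phi\,d\nu_{x,t;s}=\int\Box\phi\,d\nu_{x,t;s}.
\end{equation}
If $\Box u=0$ and $\lambda\in\RR$, then
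\begin{equation}\label{bochner}
\Box u^2=-2|\nabla u|^2,\qquad \Box e^{\lambda u}=-\lambda^2|\nabla u|^2e^{\lambda u},\qquad \Box|\nabla u|^2=-2|\nabla^2u|^2 .
\end{equation}
Writing $K(x,t;\cdot,t-\tau)=(4\pi\tau)^{-n/2}e^{-f}$, the pointed Nash entropy is
$$\cN_{x,t}(\tau)=\int f\,d\nu_{x,t;t-\tau}-\frac n2 .$$
The parabolic ball $P^*(x,t;r)$ consists of the points $(x',t')\in M\times[0,T)$ with $|t'-t|\leq r^2$ such that $\nu_{x,t;t-r^2}$ and $\nu_{x',t';t-r^2}$ are at $W_1$-distance less than $r$ with respect to $g(t-r^2)$.

Constants $c,C>0$ may depend on the flow and may change from line to line. The following estimates are known. For (1), (2) and (5) see \cite{P} and \cite[Proposition 5.2, Theorems 7.1, 8.1 and 9.8]{B1}. Item (3) is from \cite{HN} and (4) is from \cite{Y}.

\begin{proposition}\label{basic}
For $0\leq s<t<T$ the following hold.
\begin{enumerate}
\item[(1)] $R\geq-C$, $\ K(x,t;y,s)\leq C(t-s)^{-n/2}$, and $\int K(x,t;y,s)\,dV_{g(t)}(x)\leq C$.
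\item[(2)] $\cN_{x,t}(\tau)$ is nonincreasing in $\tau$ and lies in $[-C,0]$.
\item[(3)] $\Var_{\nu_{x,t;s}}(\phi)\leq2(t-s)\int|\nabla\phi|^2d\nu_{x,t;s}$ for every Lipschitz function $\phi$.
\item[(4)] $\|\phi\|^2_{L^{2n/(n-2)}}\leq C\int(4|\nabla\phi|^2+R\phi^2)\,dV+C'\int\phi^2dV$ on every time slice.
\item[(5)] If $2r^2\leq t$, then $B_{g(t)}(x,r)$ and every time slice of $P^*(x,t;r)$ have volume at most $Cr^n$.
\end{enumerate}
\end{proposition}

The next definition follows \cite[Section 5]{B3}. The first notion is Bamler's weak splitting. For the other two we keep only the part of his conditions that we use.

\begin{definition}
Let $J=[t-\epsilon^{-1}r^2,\,t-\epsilon r^2]\subset[0,T)$. The point $(x,t)$ is called
\begin{enumerate}
\item $(k,\epsilon,r)$-split if there are smooth functions $u_1,\dots,u_k$ on $M\times J$ such that
$$r^{-1}\int_J\int|\Box u_a|\,d\nu_{x,t;s}\,ds\leq\epsilon,\qquad r^{-2}\int_J\int|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\,d\nu_{x,t;s}\,ds\leq\epsilon;$$
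\item $(\epsilon,r)$-selfsimilar if $\big|\frac{d}{d\tau}(\tau\cN_{x,t}(\tau))-\cN_{x,t}(r^2)\big|\leq\epsilon$ whenever $t-\tau\in J$;
\item $(\epsilon,r)$-static if $r^2\int_J\int|\Ric|^2d\nu_{x,t;s}\,ds\leq\epsilon$.
\end{enumerate}
\end{definition}

\begin{definition}\label{admissible}
A sequence $(x_i,t_i,r_i)$ with $(x_i,t_i)\in M\times[0,T)$ and $r_i>0$ is admissible if
$$r_i\to0,\qquad \frac{T-t_i}{r_i^2}\to0,\qquad \cN_{x_i,t_i}(\tau r_i^2)\to W\quad\text{for all }\tau>0,$$
where $W$ does not depend on $\tau$. We then write
$$g_i(t)=r_i^{-2}g(t_i+r_i^2t),\qquad \nu^i_t=\nu_{x_i,t_i;\,t_i+r_i^2t}.$$
\end{definition}

The following two theorems are due to Bamler. The first combines \cite[Theorems 2.4, 2.5, 2.18, 15.50 and Propositions 7.1, 12.1]{B3} with the compactness theory of \cite{B2}. The second is \cite[Proposition 11.2]{B3}; our set $S$ is contained in his effective stratum.

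\begin{theorem}\label{limit}
After passing to a subsequence of an admissible sequence, the pairs $(g_i,\nu^i)$ $\mathbb F$-converge to the flow of a singular shrinking soliton $(X,g_X,f)$ with the following properties.
\begin{enumerate}
\item[(1)] $X$ is locally compact and is the metric completion of a connected Riemannian $n$-manifold $(\cR,g_X)$. The set $X\setminus\cR$ has Minkowski dimension at most $n-4$. Locally on $X$, balls of radius $\sigma\leq1$ have volume $O(\sigma^n)$.
\item[(2)] The measure $d\mu=(4\pi)^{-n/2}e^{-f}dV$ is a probability measure on $\cR$, and on $\cR$,
$$\Ric+\nabla^2f=\tfrac12g_X,\qquad R+|\nabla f|^2=f-W,\qquad R\geq0 .$$
\item[(3)] The convergence is smooth on the regular part. In particular, for each $\tau>0$ there are embeddings $\psi_i$ into $M$ of open sets exhausting $\cR$ such that $\tau^{-1}\psi_i^*g_i(-\tau)\to g_X$ and $\psi_i^*\nu^i_{-\tau}\to\mu$ in $C^\infty_{loc}$.
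\item[(4)] If $\Ric\equiv0$, then $X$ is a metric cone, and $\cR$ is a Riemannian cone away from the vertex.
\item[(5)] If $(x_i,t_i)$ is $(k,\epsilon_i,r_i)$-split with $\epsilon_i\to0$, then $X$ splits off $\RR^k$. This means that $\cR=\cR_N\times\RR^k$ as Riemannian manifolds, so that $X=N\times\RR^k$, where $N$ is the completion of $\cR_N$.
\end{enumerate}
\end{theorem}

We call such an $X$ a \emph{model}, and we call $N$ the \emph{cross-section} of the splitting. With $s_i=t_i-r_i^2$ we have $(T-s_i)/r_i^2\to1$. So a model is a limit of the Type I rescalings $(T-s_i)^{-1}g(s_i)$.

\begin{theorem}\label{cover}
Let $0<\sigma<\epsilon$ and $2r_0^2\leq t_0$. Let $S$ be the set of points at which there is no $r\in(\sigma r_0,\epsilon r_0)$ with one of the following properties.
\begin{enumerate}
\item[(a)] The point is $(\epsilon,r)$-selfsimilar and $(k+1,\epsilon,r)$-split.
\item[(b)] The point is $(\epsilon,r)$-selfsimilar and $(\epsilon,r)$-static.
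\end{enumerate}
Then $S\cap P^*(x_0,t_0;r_0)$ is covered by at most $C_\epsilon\sigma^{-k-\epsilon}$ parabolic balls of radius $\sigma r_0$ centered in $P^*(x_0,t_0;r_0)$.
\end{theorem}

We shall use two simple consequences. The first says that models occur in every long range of scales.

\begin{lemma}\label{pigeon}
Let $0<a_i<b_i\to0$ with $a_i/b_i\to0$, and let $(x_i,t_i)$ satisfy $T-t_i\leq a_i^2$. After passing to a subsequence, there are $r_i$ with $a_i/r_i\to0$ and $r_i/b_i\to0$ such that $(x_i,t_i,r_i)$ is admissible.
\end{lemma}

\begin{proof}
Divide $[\log a_i,\log b_i]$ into $p_i=\lfloor\sqrt{\log(b_i/a_i)}\rfloor$ equal intervals. Both $p_i$ and the common length tend to infinity. By Proposition \ref{basic}(2), $\cN_{x_i,t_i}(r^2)$ varies by at most $C/p_i$ as $\log r$ runs over one of these intervals. Take $\log r_i$ to be its midpoint, and pass to a subsequence along which $\cN_{x_i,t_i}(r_i^2)$ converges.
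\end{proof}

\begin{lemma}\label{cutoff}
Let $\phi$ be a compactly supported Lipschitz function on a model $X$. There are $\phi_j\in C_c^\infty(\cR)$, supported in a fixed compact subset of $X$, such that $\phi_j\to\phi$ in $W^{1,2}(dV)$ and
$$\min(0,\inf\phi)\leq\phi_j\leq\max(0,\sup\phi).$$
\end{lemma}

\begin{proof}
By Theorem \ref{limit}(1), the $2\sigma$-neighborhood of $X\setminus\cR$ has volume $O(\sigma^3)$ in any compact set. Let $\eta_\sigma$ be the piecewise linear function of the distance to $X\setminus\cR$ which is $0$ up to distance $\sigma$ and $1$ beyond distance $2\sigma$. Then $\int|\nabla\eta_\sigma|^2dV=O(\sigma)$ on compact sets, so $\eta_\sigma\phi\to\phi$ in $W^{1,2}$. Now mollify $\eta_\sigma\phi$ inside $\cR$.
\end{proof}

\section{The case when the cross-section is not compact}

In this section we fix an admissible sequence $(x_i,t_i,r_i)$ with model $X=N\times\RR^k$, $k\geq0$, and we assume that $N$ is not compact.

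Let $y_1,\dots,y_k$ be the coordinates on $\RR^k$. The soliton equation gives $\nabla(\partial f/\partial y_a)=\frac12\nabla y_a$. So after a translation, $f=f_N+|y|^2/4$, where $f_N$ is a soliton potential on $\cR_N$ satisfying $R+|\nabla f_N|^2=f_N-W$. Define
$$\rho=2\sqrt{f_N-W+1}.$$
Then
\begin{equation}\label{rho}
\rho\geq2,\qquad|\nabla\rho|\leq1,\qquad\langle\nabla\rho,\nabla y_a\rangle=0,\qquad 0\leq R\leq\rho^2/4,\qquad d\mu=c\,e^{-\rho^2/4-|y|^2/4}\,dV .
\end{equation}
In particular $\rho$ extends to a $1$-Lipschitz function on $X$, and $\Var_\mu(y_a)=2$.

By Proposition \ref{basic}(1) and (2), the potentials $f_i$ of the measures $\nu^i_{-1}$ satisfy $f_i\geq-C$ and $\int f_i\,d\nu^i_{-1}\leq n/2$. Fatou's lemma gives $\int f\,d\mu<\infty$, and therefore
\begin{equation}\label{mean}
\int\rho\,d\mu<\infty .
\end{equation}

\begin{lemma}\label{volume}
There exists $c>0$ such that $\Vol B(p,1/\rho(p))\geq c\,\rho(p)^{-n}$ for all $p\in\cR$.
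\end{lemma}

\begin{proof}
Under rescaling, the last term in Proposition \ref{basic}(4) acquires the factor $r_i^2$. In the limit,
$$\|\phi\|^2_{L^{2n/(n-2)}}\leq C\int(4|\nabla\phi|^2+R\phi^2)\,dV$$
for $\phi\in C_c^\infty(\cR)$. As $R$ is bounded on bounded sets, Lemma \ref{cutoff} extends this to compactly supported Lipschitz functions on $X$.

Let $\sigma\leq1/\rho(p)$. On $B(p,\sigma)$ we have $\rho\leq2\rho(p)$, and so $R\leq\sigma^{-2}$. Put $v(\sigma)=\sigma^{-n}\Vol B(p,\sigma)$. The test function $(\sigma-d(p,\cdot))_+$ gives
$$v(\sigma)\geq c\,v(\sigma/2)^{\frac{n-2}{n}} .$$
Iterate this inequality. Since $p$ is a regular point, $v(2^{-j}\sigma)$ tends to the volume of the Euclidean unit ball, and we obtain $v(\sigma)\geq c^{n/2}$.
\end{proof}

The next lemma is the only place where noncompactness is used.

\begin{lemma}\label{saturation}
$\displaystyle\liminf_{\lambda\to\infty}\lambda^{-2}\log\int e^{\lambda\rho}\,d\mu\geq1$.
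\end{lemma}

\begin{proof}
We first show that $\rho$ is unbounded. Otherwise, by Lemma \ref{volume} and (\ref{rho}), the balls $B(p,1/2)$ with $p\in\cR_N\times\{0\}$ would have $\mu$-measure bounded below. But $N$ is a complete, locally compact, noncompact length space, hence unbounded. So infinitely many of these balls are disjoint, which contradicts $\mu(\cR)=1$.

Since $\cR_N$ is connected, for each large $\lambda$ there is $p\in\cR_N\times\{0\}$ with $\rho(p)=2\lambda$. On $B(p,1/(2\lambda))$,
$$\lambda\rho-\frac{\rho^2}{4}-\frac{|y|^2}{4}=\lambda^2-\frac{(\rho-2\lambda)^2+|y|^2}{4}\geq\lambda^2-1 .$$
By Lemma \ref{volume}, $\int e^{\lambda\rho}d\mu\geq c\lambda^{-n}e^{\lambda^2}$.
\end{proof}

We now return to the smooth flows. In the next proposition and its corollary, all quantities refer to the rescaled flow $g_i$.

\begin{proposition}\label{key}
Let $0<\delta<1/2$. For all large $i$ there exist a point $(x',t')\in M\times(-\delta,0)$ and smooth solutions $u_0,\dots,u_k$ of the heat equation on $M\times[-1,0]$ with the following property. For every unit vector $\xi\in\RR^{k+1}$, the function $u_\xi=\sum\xi_au_a$ satisfies
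\begin{equation}\label{keyeq}
|\nabla u_\xi|^2(x',t')\geq1-\delta,\qquad\int|\nabla u_\xi|^2\,d\nu_{x',t';-1}\leq1+\delta .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The initial data.} By Lemma \ref{saturation}, (\ref{mean}) and monotone convergence, we can fix $\lambda>0$ and then $L>0$ such that $w=\min(\rho,L)$ satisfies
\begin{equation}\label{d1}
\log\int e^{\lambda w}d\mu-\lambda\int w\,d\mu>\Big(1-\frac{\delta^2}{2}\Big)\lambda^2 .
\end{equation}
Then fix $\beta>0$ with
\begin{equation}\label{beta}
(2k+2)\,e^{\lambda L}\beta<\delta^2/2 .
\end{equation}

The functions $w,y_1,\dots,y_k$ lie in $W^{1,2}(\mu)$. By (\ref{rho}), the Gram matrix of their gradients is at most the identity almost everywhere. Cutting off at infinity and applying Lemma \ref{cutoff}, we approximate them in $W^{1,2}(\mu)$ by $w_0,w_1,\dots,w_k\in C_c^\infty(\cR)$ with $0\leq w_0\leq L$. The Gram matrices then converge in $L^1(\mu)$.

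Let $h_0$ be the positive part of the largest eigenvalue of $(\langle\nabla w_a,\nabla w_b\rangle-\delta_{ab})$. For a good enough approximation, (\ref{d1}) holds for $w_0$, and
\begin{equation}\label{d2}
\int h_0\,d\mu<\beta,\qquad\Var_\mu(w_a)>2-2\beta\quad(1\leq a\leq k).
\end{equation}

Transplant the $w_a$ to $(M,g_i(-1))$ by the embeddings $\psi_i$, extend them by zero, and define $h_0$ there by the same formula. The functions $w_a$, $w_a^2$, $e^{\lambda w_0}-1$ and $h_0$ are supported in the image of a fixed compact subset of $\cR$. Hence for large $i$, (\ref{d1}) and (\ref{d2}) hold on $M$ with $\nu^i_{-1}$ in place of $\mu$. Fix such an $i$ and write $\nu_t=\nu^i_t$.

\emph{Step 2. A pointwise upper bound.} Let $u_a$ and $h$ solve the heat equation on $M\times[-1,0]$ with initial values $w_a$ and $h_0$. By (\ref{bochner}), $|\nabla u_\xi|^2$ is a subsolution. So for every unit vector $\xi$ and every $(x,t)$,
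\begin{equation}\label{upper}
|\nabla u_\xi|^2(x,t)\leq\int|\nabla u_\xi|^2\,d\nu_{x,t;-1}\leq1+h(x,t).
\end{equation}
Thus the matrix $Q_{ab}=(1+h)\delta_{ab}-\langle\nabla u_a,\nabla u_b\rangle$ is positive semi-definite everywhere. It suffices to find $(x',t')\in M\times(-\delta,0)$ at which
\begin{equation}\label{goal}
h+\operatorname{tr}Q<\delta .
\end{equation}
Indeed, at such a point $|\nabla u_\xi|^2\geq1-\operatorname{tr}Q$, which gives the first inequality in (\ref{keyeq}), and (\ref{upper}) gives the second.

\emph{Step 3. Averaging against a tilted measure.} Let
$$Z(t)=\int e^{\lambda u_0}d\nu_t,\qquad d\tilde\nu_t=Z(t)^{-1}e^{\lambda u_0}d\nu_t .$$
The $\tilde\nu_t$ are probability measures, and $\tilde\nu_t\leq e^{\lambda L}\nu_t$ because $0\leq u_0\leq L$. By (\ref{dual}) and (\ref{bochner}),
$$\frac{d}{dt}\log Z=-\lambda^2\int|\nabla u_0|^2d\tilde\nu_t,\qquad\log Z(0)=\lambda u_0(x_i,0)=\lambda\int w_0\,d\nu_{-1}.$$
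Therefore (\ref{d1}) says that
$$\int_{-1}^0\int|\nabla u_0|^2\,d\tilde\nu_t\,dt>1-\frac{\delta^2}{2}.$$
Also $\int h\,d\nu_t=\int h_0\,d\nu_{-1}<\beta$ for all $t$. It follows that
\begin{equation}\label{e1}
\int_{-1}^0\int(h+Q_{00})\,d\tilde\nu_t\,dt\leq\frac{\delta^2}{2}+2e^{\lambda L}\beta .
\end{equation}
For $a\geq1$, (\ref{dual}) and (\ref{bochner}) give
$$2\int_{-1}^0\int|\nabla u_a|^2d\nu_t\,dt=\Var_{\nu_{-1}}(w_a)>2-2\beta .$$
Since $Q_{aa}\geq0$,
\begin{equation}\label{e2}
\int_{-1}^0\int Q_{aa}\,d\tilde\nu_t\,dt\leq e^{\lambda L}\int_{-1}^0\int Q_{aa}\,d\nu_t\,dt\leq2e^{\lambda L}\beta .
\end{equation}
Adding (\ref{e1}) and the $k$ inequalities (\ref{e2}), and using (\ref{beta}), we obtain
$$\int_{-1}^0\int(h+\operatorname{tr}Q)\,d\tilde\nu_t\,dt<\delta^2 .$$
The integrand is nonnegative, so it cannot be at least $\delta$ on all of $M\times(-\delta,0)$. This proves (\ref{goal}).
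\end{proof}

\begin{corollary}\label{allscales}
In the situation of Proposition \ref{key}, for every $0<\tau\leq1/2$ and all $0\leq a,b\leq k$,
$$\frac1\tau\int_{t'-\tau}^{t'}\int|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\,d\nu_{x',t';s}\,ds\leq7\sqrt\delta .$$
\end{corollary}

\begin{proof}
Fix a unit vector $\xi$, and put $\phi=|\nabla u_\xi|$ and $\nu'_s=\nu_{x',t';s}$. The function $q(s)=\int\phi^2d\nu'_s$ has derivative $-2\int|\nabla^2u_\xi|^2d\nu'_s$. By (\ref{keyeq}),
$$|q(s)-1|\leq\delta,\qquad\int_{-1}^{t'}\int|\nabla^2u_\xi|^2d\nu'_s\,ds\leq\delta .$$
Let $\bar\phi=\int\phi\,d\nu'_s$. The Cauchy-Schwarz inequality and Proposition \ref{basic}(3) give
$$\int|\phi^2-q|\,d\nu'_s\leq2\int|\phi^2-\bar\phi^2|\,d\nu'_s\leq4\sqrt{q\Var_{\nu'_s}(\phi)}\leq8\Big((t'-s)\int|\nabla^2u_\xi|^2d\nu'_s\Big)^{1/2}.$$
Integrating in $s$ and using Cauchy-Schwarz again,
$$\int_{t'-\tau}^{t'}\int|\phi^2-1|\,d\nu'_s\,ds\leq\delta\tau+6\sqrt\delta\,\tau\leq7\sqrt\delta\,\tau .$$
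The corollary follows on taking $\xi=e_a$ and $\xi=(e_a\pm e_b)/\sqrt2$.
\end{proof}

\begin{theorem}\label{reduction}
Suppose that $N$ is not compact, and let $\Lambda_i\to\infty$. Then there are indices $i_j\to\infty$ and an admissible sequence $(x'_j,t'_j,r'_j)$, with $r_{i_j}/\Lambda_{i_j}\leq r'_j\leq r_{i_j}$, whose model splits off $\RR^{k+1}$.
\end{theorem}

\begin{proof}
Let $\delta_j\to0$ with $\delta_j\leq1/4$. Choose $i=i_j$ so large that Proposition \ref{key} holds for $\delta_j$, that $T-t_i\leq\delta_jr_i^2$, and that $\Lambda_i\geq\delta_j^{-1/4}$. Let $(x'_j,t'_j)$ be the resulting point, with $t'_j$ measured in the original time. Then
$$T-t'_j\leq2\delta_jr_i^2\leq\big(\delta_j^{1/4}r_i\big)^2 .$$
By Lemma \ref{pigeon}, along a subsequence there are $\sigma_j\in[\delta_j^{1/4},\delta_j^{1/8}]$ such that $(x'_j,t'_j,r'_j)$ is admissible, where $r'_j=\sigma_jr_i$.

Set $\epsilon_j=\delta_j^{1/8}$. For large $j$ we have $\epsilon_j^{-1}\sigma_j^2\leq1/2$ and $7\sqrt{\delta_j}/\epsilon_j\leq\epsilon_j$. Corollary \ref{allscales} with $\tau=\epsilon_j^{-1}\sigma_j^2$ then shows that $(x'_j,t'_j)$ is $(k+1,\epsilon_j,r'_j)$-split. Theorem \ref{limit}(5) completes the proof.
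\end{proof}

\section{The case when $\kappa=0$}

If $\kappa=0$, then every model is compact by Theorem \ref{reduction}. We show that a compact model accounts for the volume of the whole manifold.

\begin{lemma}\label{compactvolume}
If an admissible sequence $(x_i,t_i,r_i)$ has a compact model $X$, then $V(t_i)/r_i^n$ is bounded.
\end{lemma}

\begin{proof}
Let $\beta>0$ be small. By Lemma \ref{cutoff} there is $\chi\in C_c^\infty(\cR)$ with $0\leq\chi\leq1$ and
$$\int(|\nabla\chi|^2+1-\chi)\,dV<\beta .$$
Transplant it to a function $\chi_i$ on $(M,g_i(-1))$. Using the heat kernel of $g_i$, set
$$A(y)=\int\chi_i\,d\nu_{y,0;-1},\qquad y\in M.$$
By Proposition \ref{basic}(1) and (3), for large $i$ and every $y\in M$,
$$A(y)(1-A(y))=\Var_{\nu_{y,0;-1}}(\chi_i)+\int\chi_i(1-\chi_i)\,d\nu_{y,0;-1}\leq C\beta .$$
So for small $\beta$ the function $A$ omits the value $1/2$. Moreover $A(x_i)\to\int\chi\,d\mu\geq1-C\beta>1/2$. Since $M$ is connected, $A>1/2$ everywhere. Integrating in $y$ and using Proposition \ref{basic}(1),
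$$\tfrac12\,r_i^{-n}V(t_i)\leq\int A\,dV_{g_i(0)}\leq C\int\chi_i\,dV_{g_i(-1)}\leq C(\Vol(X)+1).$$
\end{proof}

\begin{proposition}\label{fano}
One always has $V(t)\geq c(T-t)^{n/2}$. The bound $V(t)\leq C(T-t)^{n/2}$ holds if and only if $\kappa=0$.
\end{proposition}

\begin{proof}
For $t<t'<T$ we have $1=\nu_{x,t';t}(M)\leq C(t'-t)^{-n/2}V(t)$. Letting $t'\to T$ gives the lower bound.

If the upper bound holds, then $\Vol(M,g_i(-1))$ is bounded along every admissible sequence. Every model then has finite volume, so $\kappa=0$.

Conversely, let $\kappa=0$ and suppose that $V(t_i)/(T-t_i)^{n/2}\to\infty$. Then $t_i\to T$, because $R\geq-C$ makes $V$ bounded. Put
$$a_i=\sqrt{T-t_i},\qquad b_i=\big(a_iV(t_i)^{1/n}\big)^{1/2}.$$
Then $b_i\to0$, $a_i/b_i\to0$ and $V(t_i)/b_i^n\to\infty$. Lemma \ref{pigeon} gives an admissible sequence $(x_i,t_i,r_i)$ with $r_i\leq b_i$. Its model is compact, which contradicts Lemma \ref{compactvolume}.
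\end{proof}

\section{The case when $\kappa>0$}

We first identify the flows which keep some of their volume.

\begin{proposition}\label{flat}
If some model is Ricci-flat, then $\kappa=n$ and $V(t)\geq c>0$.
\end{proposition}

\begin{proof}
We use Perelman's pseudolocality theorem \cite[Theorem 10.3]{P}. It gives $\eta=\eta(n)>0$ with the following property. Suppose that at some time a ball $B(x,\ell)$ satisfies $|\Rm|\leq\ell^{-2}$ and has at least $1-\eta$ times the Euclidean volume. Then $|\Rm|\leq(\eta\ell)^{-2}$ on the balls of radius $\eta\ell$ about $x$ for a further time $(\eta\ell)^2$, as long as the flow exists.

By Theorem \ref{limit}(4) the model is a cone. Dilating a small ball about a regular point, we find such balls, with strict inequalities and with $\ell$ as large as we like, relatively compact in $\cR$. Fix $\ell$ with $\eta\ell$ large. Then fix $i$ so large that $(M,g_i(-1))$ contains such a ball and $T-t_i\leq r_i^2$. Pseudolocality and the usual distance distortion estimate show that the curvature stays bounded until the time $T$ on the concentric $g_i(-1)$-ball of radius one. By Shi's estimates, $g(t)$ converges smoothly to a metric $g(T)$ on a smaller nonempty open set $U$. In particular $V(t)\geq c>0$.

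Choose $x\in U$ and time-independent functions $u_1,\dots,u_n\in C_c^\infty(U)$ whose $g(T)$-gradients are orthonormal at $x$. Then $|\Box u_a|\leq C$. Applying (\ref{dual}) to functions in $C_c^\infty(U)$ shows that $\nu_{x,t;s}$ tends to the Dirac mass at $x$ as $s\to T$, uniformly in $t\in(s,T)$. Take an admissible sequence $(x,t_j,r_j)$ from Lemma \ref{pigeon}. For each $\epsilon>0$, the point $(x,t_j)$ is then $(n,\epsilon,r_j)$-split for large $j$. By Theorem \ref{limit}(5) the model is $\RR^n$.
\end{proof}

\begin{proposition}\label{decay}
If $\kappa<n$, then $V(t)\leq C_\epsilon(T-t)^{(n-\kappa)/2-\epsilon}$ for every $\epsilon>0$.
\end{proposition}

\begin{proof}
Let $r_0^2=T/8$. We claim that for all sufficiently small $\epsilon$, no point $(x,t)$ satisfies (a) or (b) of Theorem \ref{cover}, with $k=\kappa$, at a scale
$$\epsilon^{-1}\sqrt{T-t}<r<\epsilon r_0 .$$
Otherwise we obtain $(x_i,t_i,r_i)$ with $\epsilon_i\to0$. Integrating the selfsimilarity condition shows that $\cN_{x_i,t_i}(\tau r_i^2)-\cN_{x_i,t_i}(r_i^2)\to0$ for every $\tau>0$. So a subsequence is admissible. In case (a) its model splits off $\RR^{\kappa+1}$, contrary to the definition of $\kappa$. In case (b) the model is Ricci-flat, by Theorem \ref{limit}(3) and Fatou's lemma, and then $\kappa=n$ by Proposition \ref{flat}. This proves the claim.

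Fix such an $\epsilon$. Let $t$ be close to $T$, and define $\sigma$ by $\sigma r_0=\epsilon^{-1}\sqrt{T-t}$. By the claim, $M\times\{t\}$ lies in the set $S$ of Theorem \ref{cover}.

The metrics $g(t-r_0^2)$ are uniformly equivalent, and the space of probability measures on $M$ is $W_1$-compact. Hence $M\times\{t\}$ is covered by a bounded number of parabolic balls $P^*(x,t;r_0)$. It is therefore covered by $C_\epsilon\sigma^{-\kappa-\epsilon}$ parabolic balls of radius $\sigma r_0$. By Proposition \ref{basic}(5),
$$V(t)\leq C_\epsilon\,\sigma^{n-\kappa-\epsilon}\leq C_\epsilon\,(T-t)^{(n-\kappa-\epsilon)/2}.$$
\end{proof}

\medskip
The results stated in the introduction now follow.

\bigskip
\noindent{\bf Proof of Theorem \ref{main2}.} Models exist by Lemma \ref{pigeon}, so $\kappa$ is defined. If $N\times\RR^\kappa$ is a model, then $N$ is compact by Theorem \ref{reduction} and the maximality of $\kappa$.

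A compact cross-section cannot have dimension one. It would be smooth by Theorem \ref{limit}(1), hence a circle, and its potential would satisfy $f_N''=1/2$. So $\kappa\neq n-1$.

Case 1 is Proposition \ref{flat}, applied to the model $\RR^n$. Case 2 follows from Propositions \ref{fano} and \ref{decay}, and case 3 from Proposition \ref{fano}. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{main1}.} Given $a_i$ and $b_i$, apply Lemma \ref{pigeon} with $t_i=T-a_i^2$ and arbitrary $x_i$. We obtain a model whose scales satisfy
\begin{equation}\label{window}
a_i/r_i\to0,\qquad r_i/b_i\to0 .
\end{equation}
If it is not compact, apply Theorem \ref{reduction} with $k=0$ and $\Lambda_i=(r_i/a_i)^{1/2}$. Along a subsequence this gives a model which splits off a line and whose scales still satisfy (\ref{window}). Repeat as long as the cross-section is not compact. After at most $n$ steps we reach a model $N\times\RR^{n-m}$ with $N$ compact.

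As the flow collapses, Proposition \ref{flat} excludes $m=0$, and we have just seen that $m\neq1$. The singular set of $N$ has codimension at least four by Theorem \ref{limit}(1). The times $s_i=t_i-r_i^2$ of the last admissible sequence have the required properties. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Corollary \ref{main3}.} Let $m=n-\kappa\geq2$, and let $N\times\RR^\kappa$ be a model. If $m\leq3$, then $N$ is a smooth compact shrinking soliton. It is a round space form by the theorems of Hamilton \cite{H} and Ivey \cite{I}, and the convergence is smooth on compact sets.

Under the hypothesis of part 1, Theorem \ref{main2} gives $m\leq2\gamma<4$, which proves that part. If $n=4$, then either $m\in\{2,3\}$ or we are in case 3 of Theorem \ref{main2}. Four-dimensional models are orbifolds by \cite[Theorem 2.46]{B3}, and part 2 follows. \hfill$\Box$

\end{document}
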